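\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scM}{\mathcal{M}}
\newcommand{\scX}{\mathcal{X}}
\newcommand{\scY}{\mathcal{Y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\DF}{DF}
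\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}

\title[Non-reductive automorphism groups in low dimension]{Non-reductive automorphism groups and K-polystability in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which K-polystability of a polarised variety forces its automorphism group to be reductive. A normal polarised surface with non-reductive automorphism group is destabilised by an explicit finitely generated filtration of its co-ordinate ring, and the same holds for varieties with a torus action of complexity at most one. Both statements are sharp: we construct a smooth K-polystable threefold whose automorphism group is not reductive. We also show that the Loewy filtration of Codogni and Dervan need not be multiplicative.
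\end{abstract}

\maketitle

By the theorem of Matsushima \cite{Mat} and its extension by Lichnerowicz, a polarised manifold $(X,L)$ with a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$ has reductive automorphism group $\Aut(X,L)$. Codogni and Dervan \cite{CD} proposed an algebraic version of this result. They attached to $(X,L)$ the Loewy filtration of its co-ordinate ring, and their main theorem states that it is admissible, equivariant, and non-trivial exactly when $\Aut(X,L)$ is non-reductive. They conjectured that it then destabilises, so that a K-polystable variety would always have reductive automorphism group.

The proof of multiplicativity, which is part of admissibility, was withdrawn in \cite{CD2}, leaving that question open. Ito \cite{Ito} found a singular toric surface and a smooth toric threefold whose Loewy filtrations do not destabilise. Reductivity itself has been proved for K-polystable Fano varieties with the anti-canonical polarisation \cite{ABHX}, and for all polarisations of smooth del Pezzo surfaces \cite{CMG} and smooth Fano threefolds \cite{ACC}.

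We show in Section \ref{loewy} that the Loewy filtration can indeed fail to be multiplicative, on a smooth rational surface. In its place we use the \emph{monodromy filtration} of an additive subgroup, defined in Section \ref{monodromy}.

\begin{theorem}\label{thmA}
Let $(X,L)$ be a polarised variety of dimension $n$, and let $\Ga$ be a subgroup of the unipotent radical of $\Aut(X,L)$. Its monodromy filtration is admissible, and is equivariant for the normaliser of $\Ga$. It is finitely generated, and destabilises $(X,L)$, in each of the following cases:
\begin{itemize}
\item[(i)] $n\leq 2$;
\item[(ii)] $\Ga$ is normalised by a torus in $\Aut(X,L)$ of dimension at least $n-1$.
\end{itemize}
\end{theorem}

By the Lie--Kolchin theorem, a non-trivial unipotent radical contains a $\Ga$ normalised by any given Borel subgroup. So (ii) applies whenever $\Aut(X,L)$ is non-reductive of rank at least $n-1$. Our main result is that beyond this range there may be no destabilising test configuration at all.

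\begin{theorem}\label{thmB}
There is a smooth K-polystable polarised threefold $(X,L)$ with
$$\Aut^0(X,L)\cong\Ga\rtimes\Gm.$$
Moreover, $\big(X\times(\P^1)^m,\,L\boxtimes\O(2,\dots,2)\big)$ is K-polystable for every $m\geq 0$.
\end{theorem}

\begin{corollary}
K-polystability implies reductivity of $\Aut(X,L)$ for all polarised varieties of dimension $n$ if and only if $n\leq 2$. For each $n\geq3$ the implication holds when $\Aut(X,L)$ has rank at least $n-1$, and fails for a smooth variety whose automorphism group has rank $n-2$.
\end{corollary}

The threefold has no cscK metric in $c_1(L)$. It is therefore also a counterexample to the original form of the Yau--Tian--Donaldson conjecture, which was first disproved by Liu \cite{Liu}.

The threefold is a $\P^2$-bundle over an elliptic curve, blown up along $27$ lines. We bound the Donaldson--Futaki invariant of an arbitrary test configuration from below by passing to initial terms, and then classify the case of equality. Apart from products, the candidates for equality all fail to be finitely generated, because $L$ is twisted by a non-torsion line bundle of degree zero. This last mechanism is that of Zariski's example \cite{Zar}. The lower bound uses ideas from Donaldson's work on toric varieties \cite{Don}, concave transforms of filtrations \cite{BC,WN,Sz}, specialisation of filtrations \cite{CS} and divisorial polytopes \cite{IS}.

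\

\noindent {\bf Notation and conventions:} We work over $\C$. A polarised variety is a normal projective variety with an ample line bundle, and its co-ordinate ring is $R=\bigoplus_k R_k=\bigoplus_k H^0(X,kL)$. We pass to Veronese subrings freely, so that $k$ is always sufficiently divisible. The log discrepancy of a valuation $v$ is $A_X(v)$.

\section{Preliminaries on K-polystability}

Filtrations $\scF^\lambda R_k$ are decreasing and indexed by $\Z$; for real $\lambda$ we put $\scF^\lambda=\scF^{\lceil\lambda\rceil}$. We write $\chi(f)=\max\{\lambda: f\in\scF^\lambda R_k\}$ for $0\neq f\in R_k$. A filtration is \emph{admissible} if $\chi(fg)\geq\chi(f)+\chi(g)$ and $|\chi|\leq \Lambda k$ on $R_k\setminus\{0\}$ for some $\Lambda$. Ample test configurations $(\scX,\scL)$ correspond to admissible filtrations whose Rees algebra $\bigoplus t^{-\lambda}\scF^\lambda R$ is finitely generated, and the central fibre is then $\operatorname{Proj}\gr_\scF R$ \cite[Section 2]{BHJ}. Expand
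\begin{align*}
\dim R_k&=a_0k^n+a_1k^{n-1}+\cdots,\\
w(k)=\sum_\lambda\lambda\dim\gr^\lambda_\scF R_k&=b_0k^{n+1}+b_1k^n+\cdots.
\end{align*}

\begin{definition}
The \emph{Donaldson--Futaki invariant} is $\DF=(b_0a_1-b_1a_0)/a_0$. A test configuration \emph{destabilises} if its normalisation has $\DF<0$, or has $\DF=0$ and is not a product. We call $(X,L)$ \emph{K-polystable} if no test configuration destabilises it.
\end{definition}

Normalisation does not increase $\DF$, and preserves it only if it is an isomorphism at the generic points of the central fibre \cite[Proposition 3.15]{BHJ}.

Suppose that $X$ is smooth and $\scX$ is normal. Choose a normal equivariant model $\scY$ dominating $X\times\P^1$ and the compactification of $\scX$ over $\P^1$, and pull all divisors back to $\scY$. The components of $\scX_0$ define valuations $v_i$ on $X$, each divisorial or trivial.

\begin{theorem}\label{BHJ}\cite[Lemma 5.17 and Section 7]{BHJ}
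There are $c_i\in\Q$ and $m_i>0$, with $\sum m_i=1$, such that $\chi(f)=\lfloor\min_i(v_i(f)+kc_i)\rfloor$ on $R_k$ and
$$\frac{b_0}{a_0}=\frac{\scL^{n+1}}{(n+1)L^n},\qquad \sum m_ic_i=\frac{(\scL-L)\cdot\scL^n}{L^n}.$$
Moreover
$$\frac{2}{a_0}\DF\geq\sum m_iA_X(v_i)+\frac{K_X\cdot\scL^n}{L^n}+\frac{2a_1}{a_0}\cdot\frac{b_0}{a_0},$$
with equality if and only if $\scX_0$ is reduced. In that case the $v_i$ are integer valued.
\end{theorem}

The formula for $b_0/a_0$ also holds for semi-ample test configurations.

On a Fano manifold $Y$, a valuation $w$ filters $H^0(Y,-kK_Y)$. Let $S(w)$ be the limit of the average weight of this filtration divided by $k$.

\begin{lemma}\label{fano}
Let $Y$ be a product of projective spaces and $w$ a divisorial or trivial valuation. Then $S(w)\leq A_Y(w)$. If equality holds, then $w$ is monomial in suitable homogeneous co-ordinates on the factors.
\end{lemma}

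\begin{proof}
As $Y$ is K\"ahler--Einstein, it is K-polystable \cite{Ber}, and the inequality is the valuative criterion \cite{Fuj,Li}. By \cite[Theorem 4.1]{BX}, a divisor achieving equality induces a special test configuration with $\DF=0$. This is a product, so $w$ comes from a one-parameter subgroup of $\Aut(Y)$.
\end{proof}

\section{The monodromy filtration}\label{monodromy}

In this section we prove Theorem \ref{thmA}. Fix $\Ga\subset\Aut(X,L)$, and assume that $R$ is generated in degree one. The action is given by a non-zero locally nilpotent derivation $D$ of $R$.

\subsection{The monodromy filtration of the co-ordinate ring}

\begin{definition}
The \emph{monodromy filtration} is
$$\scM^\lambda R_k=\sum_{i,j\geq0,\ i-j\geq\lambda}\im D^i\cap\ker D^{j+1}.$$
\end{definition}

Up to indexing, this is Deligne's filtration of the nilpotent operator $D$ \cite[Section 1.6]{Del}. In a Jordan block $f,Df,\dots,D^rf$, the vector $D^if$ has weight $2i-r$. The filtration is preserved by linear maps commuting with $D$ and is compatible with tensor products. Applied to $R_k\otimes R_l\to R_{k+l}$, this shows that $\scM$ is multiplicative. The Jordan blocks of $R_k$ have size $O(k)$, so $\scM$ is admissible. It depends only on the line $\C D$, so the normaliser of $\Ga$ preserves it. The weights are symmetric about zero, and hence $w(k)=0$ for all $k$.

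The grading of $\gr_\scM R_k$ and the operator of degree two induced by $D$ extend uniquely to an action of $SL_2$. A linear map between $SL_2$-modules which commutes with a Borel subgroup is equivariant, so $SL_2$ acts on $\gr_\scM R$ by ring automorphisms. Two explicit degenerations to varieties with an $SL_2$-action are used in the same way in \cite[Section 2]{ACC}. Additive subgroups are used to produce arcs, rather than test configurations, in \cite[Section 5]{DR}.

\begin{proposition}\label{destab}
If $\Ga$ lies in the unipotent radical $U$ of $\Aut(X,L)$ and $\scM$ is finitely generated, then $\scM$ destabilises $(X,L)$.
\end{proposition}

\begin{proof}
The associated test configuration $\scX$ has $\DF=0$. Suppose that it does not destabilise. Its normalisation is then the product defined by a $\Gm$-action $\rho$ on $(X,L)$, and the induced map $X\to(\scX_0)_{\mathrm{red}}$ is finite and birational. Hence the $SL_2$-action on $(\scX_0,\scL_0)$ lifts to $(X,L)$, with its maximal torus acting by $\rho$.

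The locally nilpotent derivation $t^{-2}D$ of the Rees algebra lifts to the normalisation. So the decomposition of $D$ into $\rho$-weights has the form $D_2+D_3+\cdots$, and $D_2$ is the raising operator of the $SL_2$-action on $X$. Since $U$ is normal, $D_2\in\operatorname{Lie}U$. The preimage of $\operatorname{Lie}U$ in $\mathfrak{sl}_2$ is thus a non-zero ideal, so $\mathfrak{sl}_2$ maps into a nilpotent Lie algebra. Therefore $SL_2$ acts trivially on $X$, and hence on $L$. The filtration defined by $\rho$ is then trivial. It contains $\scM$, so $\scM^1R=0$ and $D=0$, a contradiction.
\end{proof}

\subsection{Finite generation}

For $f\neq0$ let $\deg f$ be the largest $i$ with $D^if\neq0$. This defines the socle filtration of $\Ga$, which comes from a valuation, as Ito observed \cite[Appendix A]{Ito}. Indeed, $\C(X)=\C(X)^{\Ga}(z)$ with $Dz=1$. Let $v$ be the divisorial valuation $-\deg_z$, and let $f_0\in R_1$ be a non-zero invariant section. For $f\in R_k$ the function $f/f_0^k$ is a polynomial in $z$, and $\deg f=kv(f_0)-v(f)$.

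\begin{lemma}\label{dreamy}
If $\gr_vR$ is finitely generated, then so is $\scM$.
\end{lemma}

\begin{proof}
Choose finitely many homogeneous $f_\alpha$ whose classes generate $\gr_vR$. Let $\scM'\subset\scM$ be the filtration generated by the elements $D^if_\alpha$, with weights $2i-\deg f_\alpha$. By the Leibniz rule, $D$ raises $\scM'$-weights by at least two. Let $f\in\im D^i\cap\ker D^{j+1}$, and write $f=D^ig$ with $\deg g\leq i+j$. Then $g$ is a combination of monomials in the $f_\alpha$, each with $\deg\leq i+j$, so $g$ has $\scM'$-weight at least $-i-j$. Thus $f$ has $\scM'$-weight at least $i-j$, and $\scM'=\scM$.
\end{proof}

\begin{proposition}\label{surface}
If $X$ is a surface, then $\gr_vR$ is finitely generated.
\end{proposition}

\begin{proof}
Take an equivariant resolution $Y$ of $X$ with a morphism $\pi$ to a smooth curve whose general fibres are orbit closures. Then $v=\ord_E$, where $E$ is the section $z=\infty$. We have $\operatorname{div}f_0=dE+Z$, where $d>0$ is the degree of $L$ on a fibre and $Z$ is effective and vertical. The ring $\gr_vR$ is a quotient of
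$$\bigoplus_{0\leq j\leq kd}H^0(Y,kL-jE).$$

For $t\in[0,d]$ let $L-tE=P_t+N_t$ be the Zariski decomposition. Since $L-tE\sim(1-t/d)L+(t/d)Z$ and $L$ is nef, $N_t\leq Z$. For each negative definite set of components of $Z$, there is a unique divisor $N$ supported on it with $L-tE-N$ orthogonal to it, and $N$ is a rational affine function of $t$. It equals $N_t$ exactly when $0\leq N\leq Z$ and $(d-t)E+Z-N$ meets $E$ and the components of $Z$ non-negatively. So $P_t$ is piecewise affine, with finitely many rational break points.

We claim that $P_t$ is semi-ample for rational $t$. This is clear for $t=0$. The divisor $P_d\sim_\Q Z-N_d$ is effective, vertical and nef, so it is pulled back from an effective $\Q$-divisor on the base.

For $0<t<d$ the divisor $P_t$ is big, so the curves orthogonal to it have negative definite intersection matrix. Negative curves are $\Ga$-invariant, hence vertical or equal to $E$. If $P_t\cdot E=0$, then $G=N_t+tE$ is orthogonal to $P_t$ and $G^2=L\cdot G\geq0$, contradicting the Hodge index theorem. So these curves are vertical. As $R^1\pi_*\O_Y=0$, every cycle supported on them has arithmetic genus at most zero. By Artin's criterion \cite[Theorem 2.3]{Art} they contract to rational singularities of a projective surface. Then $P_t$ is the pull-back of a $\Q$-Cartier divisor, which is ample by the Nakai criterion. This proves the claim.

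The multi-section ring of finitely many semi-ample divisors is finitely generated \cite{Zar}. Applying this to the end points of each interval on which $P_t$ is affine, we see that the part of the displayed ring lying over that interval has a finitely generated Veronese subring. Being a domain, this part is itself finitely generated, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{destab} and Lemma \ref{dreamy} it suffices that $\gr_vR$ be finitely generated. Polarised curves have reductive automorphism group, so (i) is Proposition \ref{surface}.

In case (ii), the torus $T$ preserves $v$. If $\Ga$ acts trivially on $\C(X)^T$, then $v$ is constant on the non-zero elements of each weight space of $R_k$, and $\gr_vR\cong R$. Otherwise $\C(X)^T$ is the function field of a curve with a non-trivial $\Ga$-action, so $X$ is rational. Take a projective $T$-equivariant resolution $Y$ on which $v=\ord_E$. It is rational with a torus action of complexity one, so its Cox ring is finitely generated \cite{HS}. Hence so are $\bigoplus_{k,j\geq0}H^0(Y,kL-jE)$ and its quotient $\gr_vR$.
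\end{proof}

\section{Examples}

We first give the example concerning the Loewy filtration. The rest of the section proves Theorem \ref{thmB}.

\subsection{A Loewy filtration which is not multiplicative}\label{loewy}

Let $\Ga$ act on $\P^2$ by $Dx=y$, $Dy=z$, $Dz=0$. Its only fixed point lies on the invariant conic $q=y^2-2xz=0$. Let $X$ be obtained by blowing up this point and four successive infinitely near points on the conic. Take $L=2mH-G$, where $H$ is the class of a line, $G$ is effective and exceptional, $-G$ is ample over $\P^2$, and $m\gg0$.

\begin{proposition}
For no $r\geq 1$ is the Loewy filtration of $(X,rL)$ multiplicative.
\end{proposition}

\begin{proof}
The five points determine the conic. So $\Aut^0(X,rL)$ is a Borel subgroup of its stabiliser $PGL_2$, and has unipotent radical $\Ga$. The Loewy filtration of the co-ordinate ring $R$ of $(X,rL)$ is therefore $R\supset DR\supset D^2R\supset\cdots$.

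If it were multiplicative, $DR$ would be an ideal. Its zero locus lies in the fixed locus, hence in the exceptional curves, along which the section $q^m$ of $L$ vanishes. By the Nullstellensatz a power of $q$ would lie in $DR\subset D\,\C[x,y,z]$. This is impossible, since each power of $q$ spans a trivial $SL_2$-summand of $\C[x,y,z]$.
\end{proof}

\subsection{A threefold over an elliptic curve}\label{threefold}

Let $C$ be an elliptic curve, $M$ a line bundle of degree $11$, $\eta$ a non-torsion line bundle of degree zero, and $Z\subset C$ a set of $27$ points. Choose a non-split extension
$$0\to\O\to V'\to M\to0,\qquad\text{and set}\quad V=V'\oplus M.$$
Let $P=\operatorname{Proj}\Sym V$, with tautological class $H$. We use local frames $x_0,x_1,x_2$ of $V$ in which $x_0$ is the section $1$ of $\O$, the pair $x_0,x_1$ spans $V'$, and $x_2$ spans the summand $M$. Let $X$ be the blow-up of $P$ along the lines $\{x_0=0\}$ in the fibres over $Z$, with exceptional divisor $E$. Write $\pi\colon X\to C$ for the projection and $X_p$ for its fibres, and put
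$$L=3H-E+\pi^*\eta\equiv-K_X+22X_p.$$

\begin{lemma}
The line bundle $L$ is ample, and $\Aut^0(X,L)\cong\Ga\rtimes\Gm$.
\end{lemma}

\begin{proof}
Every non-zero quotient bundle of $V'$ has positive degree, so $V$ is ample \cite{Har}. Thus $H-\epsilon E$ is ample for small $\epsilon>0$. The strict transform of $\{x_0=0\}$ is $C\times\P^1$, of class $H-E$. On it, $H-\frac{11}{27}E$ has bidegree $(0,1)$. Being a convex combination of $H$ and $H-E$, this class is non-negative on all other curves too, so it is nef. As $\frac13<\frac{11}{27}$, the class $H-\frac13E$ is ample.

The connected linear group $\Aut^0(X,L)$ acts trivially on $C$ and descends to $P$. So it consists of automorphisms $g$ of $V$ preserving the $27$ lines, modulo scalars. The image of $g(x_0)$ in $H^0(M\oplus M)$ vanishes on $Z$, hence is zero, and we may normalise $g(x_0)=x_0$. As $\Hom(M,\O)=0$, such $g$ correspond to the elements of $\Aut(M\oplus M)=GL_2$ fixing the extension class. This is the stabiliser of a non-zero vector, namely $\Ga\rtimes\Gm$. Here $\Gm$ scales $x_2$, and $\Ga$ adds to $x_1$ a multiple of $x_2$.
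\end{proof}

Let $\Delta=\{\xi\in\R_{\geq0}^3:\xi_0+\xi_1+\xi_2=3\}$, with centre $\xi^\circ=(1,1,1)$. We give $\Delta$ the measure $d\xi_1d\xi_2$, and give each edge length $3$. Define functions on $\Delta$ by
$$s=\xi_1+\xi_2,\qquad c=\max(s-2,0),\qquad d=11s-27c=\min(11s,\,54-16s).$$
We call $\{s\leq2\}$ and $\{s\geq2\}$ the two \emph{pieces} of $\Delta$. Direct integration gives
\begin{equation}\label{moments}
\int_\Delta d=63,\qquad\int_\Delta sd=126,\qquad\int_{\partial\Delta}d=90.
\end{equation}
In particular $\xi^\circ$ is the barycentre of $\Delta$ both for Lebesgue measure and for the measure with density $d$.

Locally over $C$, a section of $kL$ is a form of degree $3k$ in $x_0,x_1,x_2$ in which the coefficient of $x^u$ vanishes on $Z$ to order at least $\max(k-u_0,0)=kc(u/k)$. Order the monomials lexicographically by $(u_0,u_2)$, so that $x_1$ precedes $x_2$, which precedes $x_0$. This filters $\pi_*(kL)$ by subbundles, with quotients
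$$\scA_{k,u}=\eta^k\otimes M^{u_1+u_2}\big(-kc(u/k)Z\big),\qquad u\in k\Delta\cap\Z^3,$$
of degree $kd(u/k)$. The degree is positive unless $u=(3k,0,0)$, where $\scA_{k,u}=\eta^k$. Hence $H^1(\scA_{k,u})=0$ for all $u$ and all $k>0$. Let $\ini(f)$ be the earliest term of $f\in R_k$. The ring of initial terms of $R$ is therefore
$$A=\bigoplus_{k,u}A_{k,u},\qquad A_{k,u}=H^0(C,\scA_{k,u}),\qquad\dim A_{k,u}=kd(u/k)\quad(k>0).$$
By \eqref{moments}, $a_0=63$ and $a_1=45$. Thus $L^3=378$ and $2a_1/a_0=10/7$.

\begin{lemma}\label{notfg}
No Veronese subring of $A$ is finitely generated.
\end{lemma}

\begin{proof}
Since $H^0(\eta^k)=0$, a non-zero product of two homogeneous elements of positive degree has $u_1+u_2\geq2$. But $A_{k,(3k-1,1,0)}\neq0$ for all $k>0$.
\end{proof}

\subsection{K-semistability of the threefold}\label{semistable}

Let $(\scX,\scL)$ be any normal ample test configuration for $(X,L)$, with filtration $\scF$. After changing the linearisation, $0\leq\chi\leq\Lambda k$ on $R_k\setminus\{0\}$. The initial terms of $\scF^\lambda R_k$ span subspaces $\bigoplus_u\scG^\lambda A_{k,u}$ of the same dimension. They form a multiplicative filtration of $A$, and
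\begin{equation}\label{weight}
w(k)=k\sum_u\int_0^\infty\dim\scG^{k\lambda}A_{k,u}\,d\lambda.
\end{equation}

The closure of $\{(u/k,\lambda):\scG^{k\lambda}A_{k,u}\neq0\}$ is a convex set
$$\Omega=\{(\xi,\lambda):\xi\in\Delta,\ \lambda\leq\tau(\xi)\},\qquad0\leq\tau\leq\Lambda.$$
A finite upper semi-continuous concave function on a polytope is continuous \cite[Theorem 10.2]{Roc}, so $\tau$ is continuous.

For $p\in C$, let $\Gamma_p$ be the set of rational triples $(u/k,\lambda,y)$ for which some non-zero $\sigma\in\scG^{k\lambda}A_{k,u}$ has $\ord_p\sigma\leq ky$. Here and below, $\ord_p\sigma$ is the order of $\sigma$ as a section of $\eta^k\otimes M^{u_1+u_2}$. The set $\Gamma_p$ is closed under rational convex combinations, so it contains every rational interior point of its closure. That closure is the epigraph of a lower semi-continuous convex function $\beta_p$ on $\Omega$. Put
$$B_p=\begin{cases}\beta_p-c&p\in Z,\\ \beta_p&p\notin Z,\end{cases}\qquad B=\sum_{p\in C}B_p.$$

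Each $B_p$ is non-negative and non-decreasing in $\lambda$. It vanishes for $\lambda\leq0$, since $\scA_{k,u}$ is base point free when $u_1+u_2>0$. Every element of $\scG^{k\lambda}A_{k,u}$, as a section of $\scA_{k,u}$, vanishes at $p$ to order at least $kB_p(u/k,\lambda)$. By semi-continuity, $B\leq d$ on $\Omega$. Finally define
$$e(\xi)=\int_0^{\tau(\xi)}\big(d(\xi)-B(\xi,\lambda)\big)\,d\lambda,\qquad\theta_p(\xi)=\tau(\xi)-\max\{\lambda:B_p(\xi,\lambda)=0\}.$$
The set $\{B_p=0\}$ is closed and convex over each piece, so $\theta_p$ is continuous.

\begin{lemma}\label{concave}
Let $\Pi$ be $\Delta$ or one of its pieces, and let $\alpha$ be affine and positive on the interior of $\Pi$. Let $g$ be a lower semi-continuous convex function on the part of $\Omega$ over $\Pi$, non-decreasing in $\lambda$, zero for $\lambda\leq0$, and at most $\alpha$. Then $\tau-\alpha^{-1}\int_0^\tau g\,d\lambda$ extends to a continuous concave function on $\Pi$.
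\end{lemma}

\begin{proof}
The function $h(\xi,y)=\max\{\lambda\leq\tau(\xi):g(\xi,\lambda)\leq y\}$ is concave and upper semi-continuous on the polytope $\{0\leq y\leq\alpha(\xi)\}$, hence continuous. By Fubini's theorem, the function in the statement equals $\int_0^1h(\xi,z\alpha(\xi))\,dz$.
\end{proof}

In particular $e=d\Psi$, with $\Psi$ continuous on $\Delta$ and concave on each piece.

\begin{lemma}\label{lower}
Let $(\xi,\lambda)$ be an interior point of $\Omega$ with $\lambda>0$, and let $u_k/k\to\xi$. Then
$$\liminf k^{-1}\dim\scG^{k\lambda}A_{k,u_k}\geq d(\xi)-B(\xi,\lambda).$$
\end{lemma}

\begin{proof}
For small $\delta>0$ choose a rational interior point $(\xi',\lambda')$ of $\Omega$ with $(1-\delta)\lambda'>\lambda$ and $\xi\in(1-\delta)\xi'+\delta\operatorname{int}\Delta$, tending to $(\xi,\lambda)$ as $\delta\to0$. Let $W_l=\scG^{l\lambda'}A_{l,l\xi'}$.

Since $\lambda'<\tau(\xi')$, some $W_l$ contains the product of a non-zero section and a complete very ample linear system. So $W_l$ defines a birational map for all divisible $l$. Its base points lie in a fixed finite set. Applying the property of $\Gamma_p$ at each of them, we can fix $l$ such that the moving part of $W_l$ has degree at least $l\gamma$, where $\gamma=d(\xi')-B(\xi',\lambda')-\delta$. The Hilbert polynomial of the image curve gives $\dim W_l^j\geq jl\gamma-O(1)$.

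Take $j=\lfloor(1-\delta)k/l\rfloor$. For large $k$ the space $A_{k-jl,\,u_k-jl\xi'}$ is non-zero. Multiplication by a non-zero element of it embeds $W_l^j$ in $\scG^{k\lambda}A_{k,u_k}$. Now let $\delta\to0$.
\end{proof}

For a continuous function $\varphi$ on $\Delta$, set
$$\scD(\varphi)=\frac{10}{7}\int_\Delta\varphi-\int_{\partial\Delta}\varphi.$$

\begin{proposition}\label{DFbound}
For every finite set $\Sigma\subset C$ we have $2\DF\geq\scD(e)+\sum_{p\in\Sigma}\int_\Delta\theta_p$.
\end{proposition}

\begin{proof}
By \eqref{weight}, Lemma \ref{lower} and Fatou's lemma, $b_0\geq\int_\Delta e$. We now bound $w(k)$ from above. Fix $\xi=u/k$, and for $0\leq\lambda\leq\tau(\xi)$ put
$$\mu(\lambda)=k(d-B)-\sum_{p\in\Sigma}\big(\lceil kB_p\rceil-kB_p\big).$$
The space $\scG^{k\lambda}A_{k,u}$ consists of sections of a line bundle of degree at most $\mu$. As $C$ is elliptic, its dimension is at most $\max(\mu,1)$.

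We have $\mu\geq k(d-B)-|\Sigma|$, and $d-B\geq d(1-\lambda/\tau)$ by convexity. Hence $\max(\mu,1)-\mu$ is bounded, and is supported on a set of length $O(1/(1+kd))$. Since $d\geq2s$, the sum of these lengths over $u$ is $O(k)$.

The function $kB_p(\xi,\cdot)$ is continuous and convex, and is positive on an interval of length $\theta_p$. Divide this interval at the points where $kB_p$ is an integer. On the part which starts at the value $j$, convexity shows that the mean of $kB_p$ is at most $j+\frac12$. So $\int(\lceil kB_p\rceil-kB_p)\,d\lambda\geq\theta_p/2$. Substituting in \eqref{weight},
\begin{equation}\label{upper}
w(k)\leq k^2\sum_ue(u/k)-\frac{k^3}{2}\sum_{p\in\Sigma}\int_\Delta\theta_p+o(k^3).
\end{equation}

Triangulate $\Delta$ by the lines $k\xi_i\in\Z$, and let $I_k$ denote piecewise linear interpolation. On each triangle $d$ is affine and $\Psi$ is concave. By uniform continuity of $\Psi$,
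$$I_ke=d\,I_k\Psi+o(1/k)\leq e+o(1/k)$$
uniformly on $\Delta$. Therefore
$$\sum_ue(u/k)=k^2\int_\Delta I_ke+\frac12\sum_{u/k\in\partial\Delta}e(u/k)+O(1)\leq k^2\int_\Delta e+\frac k2\int_{\partial\Delta}e+o(k).$$
With \eqref{upper}, this gives $b_0=\int_\Delta e$ and $2b_1\leq\int_{\partial\Delta}e-\sum_{p\in\Sigma}\int_\Delta\theta_p$. Since $2\DF=\frac{10}7b_0-2b_1$, the result follows.
\end{proof}

\begin{lemma}\label{positive}
If $\Phi$ is continuous and concave on $\Delta$, then $\scD(d\Phi)\geq0$, with equality only if $\Phi$ is affine.
\end{lemma}

\begin{proof}
Let $\varphi(s)$ be the mean of $\Phi$ on the segment $\xi_1+\xi_2=s$. It is the average of the restrictions of $\Phi$ to the rays from the vertex $s=0$, so it is concave. The values of $\Phi$ at the two ends of the segment add up to at most $2\varphi(s)$. Regard $d$ as a function of $s$, with $d(3)=6$. Then
$$\scD(d\Phi)\geq-18\varphi(3)-\int_0^3Q''\varphi\,ds,$$
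where $Q$ is defined by
$$Q''(s)=\Big(2-\frac{10}7s\Big)d(s),\qquad Q(0)=Q'(0)=0.$$
The function $Q$ plays the role of the extremal polynomial of \cite{ACGT}. We have $\int_0^3d(s)\,ds=36$, so \eqref{moments} gives
$$Q'(3)=72-90=-18,\qquad Q(3)=3Q'(3)-(126-180)=0.$$
As $Q$ is strictly convex on $(0,\frac75)$ and strictly concave on $(\frac75,3)$, it is positive on $(0,3)$. Integrating by parts, $\scD(d\Phi)\geq-\int Q\varphi''\geq0$.

If equality holds, then $\Phi$ is affine on each segment $s=\mathrm{const}$ and on each ray from the vertex. Hence it is affine.
\end{proof}

The function $\Psi$ need not be concave across $s=2$. The terms $\theta_p$ with $p\in Z$ compensate for this.

\begin{proposition}\label{Kss}
We have $\DF\geq0$. If $\DF=0$, then $B=0$ and $\tau$ is affine.
\end{proposition}

\begin{proof}
Note that $0\leq s/3-c\leq2/3$ on $\Delta$. The function
$$B'=\sum_{p\notin Z}\beta_p+\sum_{p\in Z}\max(\beta_p-s/3,\,0)$$
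is convex on all of $\Omega$, and $0\leq B'\leq B\leq d$. Apply Lemma \ref{concave} to $B'$ on $\Delta$, first with $\alpha=11s$ and then with $\alpha=54-16s$. The minimum of the two resulting functions is
$$\Phi=\tau-\frac1d\int_0^\tau B'\,d\lambda,$$
which is therefore continuous and concave. For $p\in Z$, the $p$-th terms of $B$ and $B'$ differ by at most $2/3$, and agree where $B_p=0$. So
$$0\leq d\Phi-e\leq\frac23\sum_{p\in Z}\theta_p,\qquad\text{and hence}\qquad\scD(e)\geq\scD(d\Phi)-\frac{20}{21}\sum_{p\in Z}\int_\Delta\theta_p.$$
For any finite $\Sigma\supset Z$, Proposition \ref{DFbound} and Lemma \ref{positive} now give
$$2\DF\geq\scD(d\Phi)+\frac1{21}\sum_{p\in\Sigma}\int_\Delta\theta_p\geq0.$$
If $\DF=0$ then every $\theta_p$ vanishes, so $B=0$, and $\tau=\Phi$ is affine.
\end{proof}

\subsection{K-polystability of the threefold}\label{polystable}

Assume now that $\DF=0$. We must show that $\scX$ is a product. Put $\lambda_0=\tau(\xi^\circ)$. By Proposition \ref{Kss}, $b_0=\int_\Delta e=63\lambda_0$, so $b_0/a_0=\lambda_0$. Since $\Delta$ has area $9/2$, Lemma \ref{lower} and Fatou's lemma give
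\begin{equation}\label{fibre}
\liminf_{k\to\infty}\frac{2}{9k^2}\int_0^\infty\#\{u:\scG^{k\lambda}A_{k,u}\neq0\}\,d\lambda\geq\frac29\int_\Delta\tau=\lambda_0.
\end{equation}
Let $K=\C(C)$, and let $v_i,c_i,m_i$ be as in Theorem \ref{BHJ}.

\begin{lemma}\label{horizontal}
Each $v_i$ is integer valued, is trivial on $K$, and satisfies $A_X(v_i)+c_i=\lambda_0$.
\end{lemma}

\begin{proof}
Choose $p$ such that $X_p$ meets the centre of $v_i$, and a small rational $\delta>0$. As $\beta_p(\xi^\circ,\cdot)=0$, there is some $f\in R_k$ with
$$\chi(f)\geq k(\lambda_0-\delta),\qquad\ini(f)=\sigma\,(x_0x_1x_2)^k,\qquad\ord_p\sigma\leq\delta k.$$
Trivialise $P$ near the fibre $P_p$. There the divisor $\frac1k\operatorname{div}(\ini f)+(1-\delta)P_p$ has simple normal crossings and coefficients at most one. A diagonal one-parameter subgroup degenerates $f$ to $\ini(f)$. By semi-continuity of log canonical thresholds \cite{DK}, the pair $(P,\frac1k\operatorname{div}f+(1-\delta)P_p)$ is log canonical near $P_p$.

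Since $K_X=K_P+E$ and $L\equiv 3H-E$, the crepant pull-back of this pair is $(X,\frac1k\operatorname{div}f+(1-\delta)X_p)$, with $f$ now a section of $kL$. Hence
$$A_X(v_i)-(1-\delta)v_i(X_p)\geq v_i(f)/k\geq\lambda_0-\delta-c_i.$$
Letting $\delta\to0$ we obtain
\begin{equation}\label{ding}
A_X(v_i)+c_i-\lambda_0\geq v_i(X_p)\geq0.
\end{equation}

For very general $q\in C$, the fibre of $\scY$ over $q$ is a semi-ample test configuration for $(X_q,L)=(\P^2,\O(3))$. Let $\lambda_q$ be its invariant $b_0/a_0$, so that $X_q\cdot\scL^3=27\lambda_q$. Its filtration contains the restriction of $\scF$. Moreover $q$ is not a base point of any non-zero $\scG^\lambda A_{k,u}$, and forms with distinct initial monomials are linearly independent. So \eqref{fibre} gives $\lambda_q\geq\lambda_0$. Using $K_X\equiv-L+22X_q$ in Theorem \ref{BHJ},
\begin{align*}
0&\geq\sum m_i\big(A_X(v_i)+c_i\big)-4\lambda_0+\frac{22\cdot27}{378}\lambda_q+\frac{10}7\lambda_0\\
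&=\sum m_i\big(A_X(v_i)+c_i-\lambda_0\big)+\frac{11}7(\lambda_q-\lambda_0).
\end{align*}
Every term on the last line is non-negative, so every term vanishes and $\scX_0$ is reduced. By \eqref{ding}, $v_i(X_p)=0$, so the centre of $v_i$ dominates $C$.
\end{proof}

\begin{lemma}\label{linear}
There is a filtration of $V$ by subbundles, with rational weights, which induces $\chi$ on each $R_k\subset H^0(\eta^k\otimes\Sym^{3k}V)$.
\end{lemma}

\begin{proof}
Consider the geometric generic fibre $\P^2_{\bar K}$, noting that $\bar K$ is abstractly isomorphic to $\C$. Each $v_i$ has finitely many extensions $w$ to it, with the same log discrepancy. Put $\chi_w=w+kc_i$ on forms of degree $3k$. By the \emph{mean} of a filtration we understand the limit of its average weight divided by $k$.

By Lemmas \ref{fano} and \ref{horizontal}, the mean $S(w)+c_i$ of $\chi_w$ is at most $\lambda_0$. On the other hand $\min_w\chi_w$, taken over all extensions of all the $v_i$, restricts to $\chi$ on $R_k$. By \eqref{fibre} its mean is at least $\lambda_0$. So all these means equal $\lambda_0$. By Lemma \ref{fano}, each $\chi_w$ is induced by a filtration of $V\otimes\bar K$.

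Any two of these filtrations are diagonal in a common basis, where they are given by two affine functions on $\Delta$. Both functions, and their minimum, have average $\lambda_0$, so they coincide. There is thus a single $\chi_w$. It is Galois invariant, and so comes from a filtration of $V\otimes K$.
\end{proof}

Choose a basis of $V\otimes K$ diagonalising this filtration, of the form
$$y_0=x_0,\qquad y_2\in x_2+Kx_0,\qquad y_1\in x_1+Kx_2+Kx_0,$$
and let $\ell_i$ be the weight of $y_i$. If $\ini(f)=\sigma x^u$, then $\sigma$ is also the coefficient of $y^u$ in $f$, so $\chi(f)\leq\ell\cdot u$. Hence $\tau(\xi)\leq\ell\cdot\xi$. Both sides have average $\lambda_0$, so $\tau(\xi)=\ell\cdot\xi$.

\begin{lemma}\label{degrees}
Let $W\subset V$ be a step of the filtration, spanned generically by the $y_i$ with $i\in I$. Then $\deg W=11\,|I\cap\{1,2\}|$.
\end{lemma}

\begin{proof}
Fix $p\in C$, with local parameter $t$ and local frame $x_0,x_1,x_2$. The stalk of $V$ at $p$ induces a lattice in each graded piece of the filtration. Put these lattices in triangular form, by adding to each $y_i$ a combination of later $y_j$ of the same weight. We obtain a frame at $p$ of the form
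$$z_i=t^{\nu_i}y_i+\sum_{\ell_j>\ell_i}\gamma_{ij}y_j,\qquad\nu_i\in\Z,\quad\gamma_{ij}\in K.$$
Taking determinants, $\nu_0+\nu_1+\nu_2=0$.

Choose $N\geq0$ with $\ord_p\gamma_{ij}\geq\nu_j-N(\ell_j-\ell_i)$ for all the $\gamma_{ij}$. The coefficient of $y^u$ in a monomial $z^\alpha$ then has order at least $\nu\cdot u-N(\ell\cdot u-\ell\cdot\alpha)$. Any $f\in R_k$ is a combination of monomials $z^\alpha$ with $\ell\cdot\alpha\geq\chi(f)$, with coefficients regular at $p$. So if $\ini(f)=\sigma x^u$, then
$$\ord_p\sigma\geq\nu\cdot u-N\big(\ell\cdot u-\chi(f)\big).$$
It follows that $\beta_p(\xi,\lambda)\geq\nu\cdot\xi-N(\tau(\xi)-\lambda)$ on $\Omega$. Take $\lambda=\tau(\xi)$. Since $B_p=0$, we get $\nu\cdot\xi\leq c(\xi)\leq1$. At the vertices of $\Delta$ this reads $3\nu_i\leq1$. The $\nu_i$ are integers with sum zero, so $\nu=0$.

Thus $\bigwedge_{i\in I}y_i=\bigwedge_{i\in I}z_i$ generates $\det W$ at $p$, and its initial term is $\bigwedge_{i\in I}x_i$. As $p$ was arbitrary, taking initial terms is an isomorphism from $\det W$ to $M^{|I\cap\{1,2\}|}$.
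\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} for $m=0$]
Let $W$ be a non-zero proper step of the filtration. If $0\notin I$, then $W$ injects into $V/\O=M\oplus M$ and has slope $11$, so it is a sum of copies of $M$. The extension is non-split, so $\Hom(M,V')=0$, and $W$ is the summand $M$. If $0\in I$, then $W\supset\O$, and $W/\O$ is zero or a line subbundle of $M\oplus M$ of degree $11$. So $W$ is $\O$, $\O\oplus M$, or $gV'$ for some $g\in\Ga$.

After applying an automorphism in $\Ga$, every such step is therefore one of
$$\O,\qquad M,\qquad\O\oplus M,\qquad V'.$$
Hence $\chi$ is diagonal in $x_0,x_1,x_2$, with weights satisfying $\ell_0\geq\ell_1$.

The ring $R$ is graded by the degree in $x_2$. If $\ell_0>\ell_1$, then on each graded piece $\chi$ is a strictly increasing function of the order in $x_0$. So $\gr_\scF R$ is a Veronese subring of $A$. By Lemma \ref{notfg} it is not finitely generated, which is absurd. Thus $\ell_0=\ell_1$. Then $\scF$ is the weight filtration of a one-parameter subgroup scaling $x_2$, and $\scX$ is a product.
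\end{proof}

\subsection{Products with projective lines}

Let $X'=X\times(\P^1)^m$, of dimension $n=m+3$, and $L'=L\boxtimes\O(2,\dots,2)$. Then $\Aut^0(X',L')=(\Ga\rtimes\Gm)\times PGL_2^m$ has rank $n-2$, and again $L'\equiv-K_{X'}+22X'_p$. We complete the proof of Theorem \ref{thmB} by giving the changes needed in the argument above.

Extend the monomial order lexicographically to the new co-ordinates. The polytope becomes $\Delta'=\Delta\times[0,2]^m$, with $s,c,d$ pulled back from $\Delta$, and $2a_1/a_0=\frac{10}7+m$. Lemmas \ref{concave} and \ref{lower} hold with the same proofs. In Proposition \ref{DFbound}, interpolate on products of triangles and intervals, affinely in each factor. This gives
$$2\DF\geq\int_{[0,2]^m}\Big(\scD(e)+\sum_{p\in\Sigma}\int_\Delta\theta_p\Big)+\Big(m\int_{\Delta'}e-\int_{\Delta\times\partial[0,2]^m}e\Big).$$
The proof of Proposition \ref{Kss} applies to the first term on each slice $\Delta\times\{y\}$. The second term is non-negative, since $e$ is concave along each interval factor, and so satisfies $\int_0^2e\geq e(0)+e(2)$ there. Hence $\DF\geq0$. If equality holds, then $B=0$ and $\tau$ is affine in each factor separately. Its Hessian is negative semi-definite with zero diagonal, so $\tau$ is affine.

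In Lemma \ref{horizontal}, replace $x_0x_1x_2$ by the product of all the homogeneous co-ordinates. The final formula is unchanged, because $n+1-(\frac{10}7+m)=\frac{18}7$ and $22\operatorname{vol}(\Delta')/\int_{\Delta'}d=\frac{11}7$. Lemma \ref{linear}, applied to $\P^2\times(\P^1)^m$, gives filtrations of $V$ and of $m$ copies of $\O^{\oplus2}$.

In Lemma \ref{degrees}, the integers $\nu_i$ sum to zero on each of these bundles. Evaluating $\nu\cdot\xi\leq1$ at the vertex of $\Delta'$ which maximises it again forces $\nu=0$. So the steps of the filtration of $V$ are as before. Those of each $\O^{\oplus2}$ have degree zero, and hence are constant.

If $\ell_0>\ell_1$, the graded ring is a Veronese subring of the Segre product of $A$ with the co-ordinate ring of $(\P^1)^m$. This is not finitely generated, by the proof of Lemma \ref{notfg}. So $\ell_0=\ell_1$, and the test configuration is a product. \qed

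\begin{thebibliography}{99}

\bibitem{ACC} H. Abban, P. Cascini and I. Cheltsov. A Matsushima theorem for K-polystable polarised smooth Fano threefolds. arXiv:2604.20440.

\bibitem{ABHX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu. Reductivity of the automorphism group of K-polystable Fano varieties. {\em Invent. Math.}, 222, 2020.

\bibitem{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman. Hamiltonian 2-forms in K\"ahler geometry III: extremal metrics and stability. {\em Invent. Math.}, 173, 2008.

\bibitem{Art} M. Artin. Some numerical criteria for contractability of curves on algebraic surfaces. {\em Amer. J. Math.}, 84, 1962.

\bibitem{Ber} R. Berman. K-polystability of $\Q$-Fano varieties admitting K\"ahler--Einstein metrics. {\em Invent. Math.}, 203, 2016.

\bibitem{BX} H. Blum and C. Xu. Uniqueness of K-polystable degenerations of Fano varieties. {\em Ann. of Math.}, 190, 2019.

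\bibitem{BC} S. Boucksom and H. Chen. Okounkov bodies of filtered linear series. {\em Compos. Math.}, 147, 2011.

\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson. Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs. {\em Ann. Inst. Fourier}, 67, 2017.

\bibitem{CMG} I. Cheltsov and J. Martinez-Garcia. Unstable polarized del Pezzo surfaces. {\em Trans. Amer. Math. Soc.}, 372, 2019.

\bibitem{CD} G. Codogni and R. Dervan. Non-reductive automorphism groups, the Loewy filtration and K-stability. {\em Ann. Inst. Fourier}, 66, 2016. arXiv:1501.03372.

\bibitem{CD2} G. Codogni and R. Dervan. Corrigendum to ``Non-reductive automorphism groups, the Loewy filtration and K-stability''. {\em Ann. Inst. Fourier}, 68:1121--1123, 2018.

\bibitem{CS} G. Codogni and J. Stoppa. Torus equivariant K-stability. arXiv:1602.03451.

\bibitem{Del} P. Deligne. La conjecture de Weil II. {\em Publ. Math. IH\'ES}, 52, 1980.

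\bibitem{DK} J.-P. Demailly and J. Koll\'ar. Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds. {\em Ann. Sci. \'Ec. Norm. Sup.}, 34, 2001.

\bibitem{DR} R. Dervan and R. Reboulet. Arcs, stability of pairs and the Mabuchi functional. arXiv:2409.13617.

\bibitem{Don} S. K. Donaldson. Scalar curvature and stability of toric varieties. {\em J. Differential Geom.}, 62, 2002.

\bibitem{Fuj} K. Fujita. A valuative criterion for uniform K-stability of $\Q$-Fano varieties. {\em J. Reine Angew. Math.}, 751, 2019.

\bibitem{Har} R. Hartshorne. Ample vector bundles on curves. {\em Nagoya Math. J.}, 43, 1971.

\bibitem{HS} J. Hausen and H. S\"u\ss. The Cox ring of an algebraic variety with torus action. {\em Adv. Math.}, 225, 2010.

\bibitem{IS} N. Ilten and H. S\"u\ss. K-stability for Fano manifolds with torus action of complexity one. {\em Duke Math. J.}, 166, 2017.

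\bibitem{Ito} A. Ito. Examples on Loewy filtrations and K-stability of Fano varieties with non-reductive automorphism groups. arXiv:1903.00652.

\bibitem{Li} C. Li. K-semistability is equivariant volume minimization. {\em Duke Math. J.}, 166, 2017.

\bibitem{Liu} J. Liu. Disproof of the Yau--Tian--Donaldson conjecture. Preprint, 2026.

\bibitem{Mat} Y. Matsushima. Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne. {\em Nagoya Math. J.}, 11, 1957.

\bibitem{Roc} R. T. Rockafellar. {\em Convex analysis}. Princeton University Press, 1970.

\bibitem{Sz} G. Sz\'ekelyhidi. Filtrations and test-configurations. {\em Math. Ann.}, 362, 2015.

\bibitem{WN} D. Witt Nystr\"om. Test configurations and Okounkov bodies. {\em Compos. Math.}, 148, 2012.

\bibitem{Zar} O. Zariski. The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface. {\em Ann. of Math.}, 76, 1962.

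\end{thebibliography}

\end{document}
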